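# Explicit spacetime and Sobolev bounds for the defocusing mass-critical NLS in dimensions $d\ge3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the defocusing $L^2$-critical Schrödinger equation on $\mathbb R^d$, $d\ge3$, we show that every solution of mass at most $M\ge2$ has scattering norm at most $\exp(M^C)$. We also show that its $\dot H^s$ norm, $0<s<1$, grows by at most a factor polynomial in $M$, uniformly in time. No symmetry is assumed.

## 1. Introduction

Let $d\ge3$, $\alpha=4/d$, $p=2+\alpha$, and consider
$$(i\partial_t+\Delta)u=F(u):=|u|^\alpha u,\qquad u(0)=u_0\in L^2(\mathbb R^d).\tag{1.1}$$

**Previous results.** Dodson [D1] proved global well-posedness in $H^s$ for $s>2/5$ when $d=3$, and for $s>(d-2)/d$ when $d\ge4$. His $H^s$ bounds grow polynomially in time.

The best known result is his later theorem [D2], which followed the radial results [TVZ, KVZ]. Every solution of mass at most $M$ is global, scatters, and satisfies $\iint|u|^p\le A(M)<\infty$. Persistence of regularity then gives $\sup_t\|u(t)\|_{H^s}\le C(M)\|u_0\|_{H^s}$ for $0\le s\le1$. For $s<0$ the problem is ill-posed [CCT].

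The proof in [D2] excludes a minimal counterexample and gives no estimate for $A(M)$ or $C(M)$. Wang [W] recently found a direct proof for the cubic equation in $d=2$; his main theorems are also qualitative. Exponential bounds are known for the radial energy-critical equation [T2]. I know of no explicit bound for $A(M)$, or for $C(M)$ with $0<s<1$.

**New results.** In both theorems $\|u_0\|_{L^2}^2\le M$, $M\ge2$, and $C$ depends only on $d$.

**Theorem 1.** *The solution of (1.1) is global, and*
$$\int_{\mathbb R}\int_{\mathbb R^d}|u|^{2+4/d}\,dx\,dt\le\exp(M^C).$$

**Theorem 2.** *If $0<s<1$ and $u_0\in H^s$, then*
$$\sup_{t\in\mathbb R}\|u(t)\|_{\dot H^s}\le C_{d,s}\,M^{C}\,\|u_0\|_{\dot H^s}.$$

The proofs do not use the theorem of [D2].

**Remark.** For $s\ge1/2$, Theorem 2 is sharp up to the value of $C$. Take $u_0=M^{1/2}\phi$ with a fixed normalized $\phi\in C_c^\infty$. Energy conservation keeps half of the mass in a fixed ball for $0\le t\le M^{-1/d}$. The Morawetz inequality $\iint|u|^p/|x|\lesssim\sup_t\|u\|_{\dot H^{1/2}}^2$ and interpolation then give $\sup_t\|u\|_{\dot H^s}\gtrsim M^{s/d}\|u_0\|_{\dot H^s}$. I do not claim that Theorem 1 is sharp.

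**Method.** A general solution, unlike a minimal one, has many frequency centres. We measure its local distance to plane waves by a quantity $E_N$. Proposition 4.4 bounds $E_N$, with polynomial constants, in terms of $|u|$ alone. The main point is that components with different velocities cross only once. Proposition 5.1 then shows that a gap in the distribution of relative frequencies prevents concentration at the corresponding scale. Pigeonholing finishes the proof.

Several ideas are borrowed. The induction on frequency is modelled on the long-time Strichartz estimate of [D2]. Truncated energies and interaction Morawetz estimates come from [CKSTT1, CKSTT2], and pigeonholing for frequency gaps from [Bo, CKSTT3]. Lemma 2.1 is a refined Strichartz inequality as in [BV], proved by a broad–narrow argument as in [BG]. Trading time ordering for spatial ordering in Lemma 4.2 follows [IK].

## 2. Notation and linear estimates

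Throughout, $u\in C(I;L^2)\cap L^p(I\times\mathbb R^d)$ is a solution on a compact interval $I$, with mass at most $M$. We may assume that $M$ is large in terms of $d$. By the local theory [CW], it suffices to prove bounds independent of $I$.

The constants $C,c>0$, and those in $\lesssim$, depend only on $d$. **The letter $B$ denotes a quantity $M^C$.** All of these may change from line to line. We fix a large constant $C_0=C_0(d)\ge d$.

Write $V=|u|^\alpha$, $D=-i\nabla$ and $\mathcal L=i\partial_t+\Delta$. The Fourier transform is unitary. Fix a smooth radial $0\le\chi\le1$ that equals $1$ for $|\xi|\le1$ and $0$ for $|\xi|\ge2$. Let $\omega=c\langle x\rangle^{-10d}$ have integral one. The symbols $\|\cdot\|_q$ and $\iint$ refer to spacetime. Put
$$X=L^2_tL_x^{\frac{2d}{d-2}},\qquad X'=L^2_tL_x^{\frac{2d}{d+2}},\qquad\|w\|_Y=\|w\|_{L^\infty L^2}+\|\mathcal Lw\|_{X'}.$$

We use three standard results.

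* **Strichartz estimates [KT].** The $Y$ norm controls all admissible norms, including $X$ and $L^p$. Also $\|w\|_Y\lesssim\|w(t_0)\|_{L^2}+\|\mathcal Lw\|_{X'}$.
* **The Christ–Kiselev lemma [CK].** Since $p>2$, the Duhamel operator composed with any multiplier $|m|\le1$ maps $X'$ to $L^p$ with norm $O(1)$.
* **Tao's bilinear estimate [T1].** If $\hat f,\hat g$ are supported in cubes of side $L$ at distance $\sim L$, and $q>\frac{d+3}{d+1}$, then $\|e^{it\Delta}f\,e^{it\Delta}g\|_q\lesssim_q L^{d-(d+2)/q}\|f\|_{L^2}\|g\|_{L^2}$.

Hölder's inequality gives
$$\||f|^{\alpha/2}w\|_2\le\|f\|_{L^\infty L^2}^{\alpha/2}\|w\|_X,\qquad\||f|^{\alpha/2}g\|_{X'}\le\|f\|_{L^\infty L^2}^{\alpha/2}\|g\|_2.\tag{2.1}$$
In particular $u\in Y$, so the norms that we absorb below are finite.

**Lemma 2.1.** *Let $|m|\le1$ and $0<\gamma\le1$. Suppose $\|m\hat w(t)\|_{L^2(Q)}\lesssim\gamma$ for all $t$ and all unit cubes $Q$. Then*
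$$\|\min(1,|m(D)w|)\|_p\lesssim\gamma^c(1+\|w\|_Y).$$

*Proof.* First let $m=1$ and $w=e^{it\Delta}f$. We may assume that $\hat f$ has compact support. Let $w_Q$ be the part of $w$ with frequencies in a dyadic cube $Q$.

Fix $(t,x)$. Start with $2^d$ cubes that meet at the origin and cover the support. Repeatedly pass to the children of the current cubes, select a child $Q$ maximizing $|w_Q(t,x)|$, and discard the children that do not touch $Q$. A discarded cube satisfies $|w_{Q'}|\le|w_Qw_{Q'}|^{1/2}$. Stopping at side $H\sim\gamma^{-1/d}$ gives
$$|w|\lesssim\max_{\operatorname{side}Q=H}|w_Q|+\sum_{L\ge H}\Big(\sum_{Q,Q'}|w_Qw_{Q'}|\Big)^{1/2},$$
where the inner sum is over cubes of side $L$ at distance $\sim L$.

By Strichartz, the first term has $L^p$ norm $\lesssim(H^{d/2}\gamma)^{1-2/p}\|f\|_{L^2}^{2/p}$. Fix $\frac{d+3}{d+1}<q<\frac p2$. By Tao's estimate, the second term has $L^{2q}$ norm $\lesssim H^{-c}\|f\|_{L^2}$. Since $2q<p$, the claim follows for free waves.

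In general, split $I$ into $n$ intervals on which $\|\mathcal Lw\|_{X'}\le n^{-1/2}\|w\|_Y$. Duhamel's formula on each interval gives the total bound $n^{1/p}(\gamma^c+n^{-1/2})(1+\|w\|_Y)$. Optimize in $n$. ∎

**Lemma 2.2.** *Let $n\in\mathbb R^d$ and $\rho(t,x)\ge0$. Suppose $\sup_t\int\rho\,dx\le B$ and*
$$\iint_{|x-y-2t\xi|\le\ell}\rho\le B\ell\qquad\text{whenever }y\in\mathbb R^d,\ \ell\ge1,\ |\xi-n|\ge C_0.$$
*If $\hat w$ is supported in $|\xi-n|\ge4C_0$ and $0<\lambda\le1$, then*
$$\iint\min(\rho^{2/d},\lambda^2)|w|^2\le B\lambda^c\|w\|_Y^2.$$

*Proof.* By Galilean invariance take $n=0$. By dyadic summation it suffices to bound $\lambda^2\iint_{\rho>\lambda^d}|w|^2$. After rescaling, this is $\iint_\Omega|w|^2$, where the time slices of $\Omega$ have measure at most $B$, and
$$|\Omega\cap\{|x-y-2t\xi|\le1\}|\le B\lambda\qquad(|\xi|\ge C_0/\lambda).\tag{2.2}$$
Moreover $w=\Pi w$, where $\Pi=1-\chi(\lambda D/2C_0)$.

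Consider a unit time interval, say $[0,1]$, and let $\Omega'$ be the part of $\Omega$ over it. Let $\|f\|_{L^2}=1$. Write $\Pi f=f'+\sum f_Q$, where the sum is over the at most $\gamma^{-2}$ unit frequency cubes with $\|f_Q\|_{L^2}>\gamma$. For $0\le t\le1$,
$$|e^{it\Delta}f_Q|^2\lesssim\langle\,\cdot-2t\xi_Q\rangle^{-d-1}*|f_Q|^2,\qquad\xi_Q\in\operatorname{supp}\hat f_Q.$$
So by (2.2) the sum contributes at most $B\gamma^{-1}\lambda^{1/2}$ in $L^2(\Omega')$. For $g=|e^{it\Delta}f'|$ and $H\ge1$ we have $g^2\le H^2\min(1,g)^2+H^{2-p}g^p$. Lemma 2.1 therefore gives $\iint_{\Omega'}g^2\le BH^2\gamma^c+CH^{2-p}$. Choosing $\gamma$ and $H$ as suitable powers of $\lambda$ yields
$$\|e^{it\Delta}\Pi f\|_{L^2(\Omega')}\le B\lambda^c.$$

Now let $g$ be any function in $L^2(\Omega)$, and expand $\|\int e^{-it\Delta}\Pi g\,dt\|_{L^2}^2$. Use the last estimate for pairs of unit intervals at distance at most $H$, and the dispersive estimate for the other pairs. The result is $B(H\lambda^c+H^{1-d/2})\|g\|_2^2$. Hence
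$$\Big\|\int e^{-it\Delta}\Pi g\,dt\Big\|_{L^2}\le\varepsilon\|g\|_2,\qquad\varepsilon=B\lambda^c.\tag{2.3}$$

By duality it remains to bound $\int_t^\infty e^{i(t-t')\Delta}\Pi g(t')\,dt'$ in $X$. The part $t'<t+\varepsilon$ is $O(\varepsilon^{1/2}\|g\|_2)$, by Minkowski and Strichartz on intervals of length $\varepsilon$.

The part $t'\in[t+\tau,t+2\tau]$ has $L^2_x$ norm at most $\varepsilon G$, by (2.3), and $L^\infty_x$ norm at most $B\tau^{(1-d)/2}G$. Here $G$ is the $L^2$ norm of $g$ over that time interval. By interpolation, its $X$ norm is at most $B(\varepsilon\tau^{-1/2})^{1-2/d}\|g\|_2$. Sum over $\tau=2^j\varepsilon$, $j\ge0$. ∎

## 3. Local distance to plane waves

Put $G(a)=|a|^{\alpha/2}a$ for $a\in\mathbb C$. We use the elementary estimates
$$\Lambda(a,b):=|G(a)-G(b)|^2\sim|a|^\alpha|a-b|^2+|a-b|^p,$$
$$\big||a|^\alpha-|b|^\alpha\big|\,(|a|+|b|)\lesssim|a-b|\,(|a|+|b|)^\alpha.\tag{3.1}$$
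Write $[f]_t=\int(V|f|^2+|f|^p)\,dx$ and $[f]=\int_I[f]_t\,dt$. Define
$$S(I)=\iint|u|^p,\qquad\kappa_N(I)=\iint|u|^p\min(1,V/N^2)^{3/4}.$$
Then $\kappa_{RN}\le\kappa_N\le R^{3/2}\kappa_{RN}$ for $R\ge1$.

We have $\kappa_1=\iint\Phi(|u|)$ with $\Phi(a)=a^p\min(1,a^\alpha)^{3/4}$. The function $\Phi(\sqrt{\cdot})$ is doubling and comparable to a convex function. So Jensen's inequality gives, for any finite measure $k$,
$$\int\Phi(|k*f|)\lesssim(1+\|k\|)^C\int\Phi(|f|),\qquad\int\Phi\big((\omega*|f|^2)^{1/2}\big)\lesssim\int\Phi(|f|).\tag{3.2}$$

Tile $\mathbb R^d$ by the lattice cubes $q$ of side $1/N$, and write $q\sim q'$ if they touch. Given plane waves $\pi_q=c_qe^{ix\cdot\xi_q}$, put
$$\mathsf e_q=\int_{3q}\Lambda(u(t),\pi_q)\,dx+|q|\sum_{q'\sim q}\min(|c_q|,|c_{q'}|)^p\min\Big(1,\frac{|\xi_q-\xi_{q'}|}N\Big).$$
Define
$$\mathcal E_N(t)=\inf_{(\pi_q)}\sum_q\mathsf e_q,\qquad E_N(I)=\int_I\mathcal E_N\,dt\le3^dS(I).$$

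Choose plane waves attaining the infimum up to a factor $2$, and set $\xi_N(t,x)=\xi_q$ for $x\in q$. This can be done measurably in $t$, because finitely supported families with rational parameters suffice. (The proof of Lemma 3.1(a) shows that the infimum is positive unless $u=0$.)

The scaling of (1.1) preserves all these spacetime quantities and rescales $N$. We therefore state most lemmas for $N=1$ and use them at every scale.

For a multiplier $m(D)f=\int f(\cdot+h)\,k(dh)$, write $\|m\|=1+\int\langle h\rangle^6|k|(dh)$.

**Lemma 3.1.** *Write $\xi(x)=\xi_1(t,x)$ and $\Delta_hu=u(x+h)-e^{ih\cdot\xi(x)}u(x)$.*

*(a) For every $h\in\mathbb R^d$,*
$$\sum_q\int_{q+h}\Lambda(u,\pi_q)+[\Delta_hu]_t+\int|u|^p\min(1,|\xi(x+h)-\xi(x)|)\,dx\lesssim\langle h\rangle^5\mathcal E_1.$$

*(b) We have $m(D)u=m(\xi(x))u+f$ with $[f]_t\lesssim\|m\|^p\mathcal E_1$. Also*
$$\|(\mathcal L-V)m(D)u\|_{X'}\le B\|m\|E_1^{1/2}.$$

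*(c) Let $T$ be self-adjoint, with kernel $|K(x,y)|\le k(y-x)$, and let $\sigma_T(x,\xi)=e^{-ix\cdot\xi}Te^{ix\cdot\xi}$. Then*
$$-2\operatorname{Im}\int V\bar u\,Tu=-\frac{2\alpha}p\int|u|^p\operatorname{Im}\sigma_T(x,\xi(x))\,dx+O\Big(\mathcal E_1\int\langle h\rangle^6k\Big).$$

The left side of (c) is the contribution of the nonlinearity to $\frac d{dt}\langle Tu,u\rangle$. In particular, for real $m\in C_c^\infty$,
$$\Big|\frac d{dt}\langle m(D)u,u\rangle\Big|\lesssim\|m\|\,\mathcal E_1.\tag{3.3}$$
We only differentiate functionals of compact frequency projections of $u$. These projections are absolutely continuous in time with values in every $H^k$.

*Proof.* (a) Two plane waves with moduli $r,r'$ satisfy $|\pi-\pi'|^2=(r-r')^2+4rr'\sin^2\ell(x)$ with $\ell$ affine. Hence
$$|\pi-\pi'|(x)\lesssim\langle\operatorname{dist}(x,q)\rangle\|\pi-\pi'\|_{L^2(q)}.$$
Apply this to the plane waves $G(\pi_q)$ along a chain $q_0\sim\dots\sim q_n$ with $1\le n\lesssim\langle h\rangle$. It gives $\int_{q_i}\Lambda(u,\pi_{q_j})\lesssim n^3\sum_l\mathsf e_{q_l}$ for all $i,j$. Summing over the translates of the chain bounds the first term. The second term follows from the first by the triangle inequality for $\Lambda^{1/2}$.

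For the third term, use the triangle inequality along the chain together with
$$\int_{q_0}|u|^p\lesssim\min_j|c_{q_j}|^p+n^3\sum_l\mathsf e_{q_l}.$$

(b) We have $f=\int\Delta_hu\,k(dh)$ and
$$(\mathcal L-V)m(D)u=\int(V(x+h)-V(x))\,u(x+h)\,k(dh).$$
Apply (a), (3.1) and (2.1).

(c) By symmetry, the left side equals
$$-\operatorname{Im}\int\!\!\int K(x,y)(V(x)-V(y))\overline{u(x)}u(y)\,dx\,dy.$$
For $a,b\ge0$ we have $(a^\alpha-b^\alpha)a^2=\frac\alpha p(a^p-b^p)+O(\Lambda(a,b))$. Together with (3.1) this gives, for $y=x+h$,
$$(V(x)-V(y))\overline{u(x)}u(y)=\frac\alpha pe^{ih\cdot\xi(x)}\big(|u(x)|^p-|u(y)|^p\big)+O\big(V|\Delta_hu|^2+|\Delta_hu|^p\big).$$
In the term containing $|u(y)|^p$, replace $\xi(x)$ by $\xi(y)$. Part (a) controls all the errors. The two main terms integrate to $\int|u|^p\sigma_T$ and its complex conjugate. ∎

**Lemma 3.2.** *Let $\|m\|,\|\tilde m\|\lesssim1$, with $\tilde m=1$ on $\operatorname{supp}m$. Put $w=m(D)u$ and $\tilde w=\tilde m(D)u$. Then*
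$$|\mathcal Lw|\lesssim|\tilde w|^\alpha|w|+|g|,\qquad\|g\|_{X'}\le BE_1^{1/2}.$$
*There is $\eta_0(d)>0$ such that $\|\tilde w\|_{L^\infty L^2}\le\eta_0$ implies $\|w\|_Y\lesssim\|\tilde w\|_{L^\infty L^2}+BE_1^{1/2}$.*

*Proof.* Write $w=m(\xi)u+f$ and $\tilde w=\tilde m(\xi)u+\tilde f$. Where $m(\xi)=0$ we have $w=f$. Elsewhere $u=\tilde w-\tilde f$, so either $|u|\le2|\tilde w|$ or $|w|\lesssim|f|+|\tilde f|$. Thus
$$V|w|\lesssim|\tilde w|^\alpha|w|+V(|f|+|\tilde f|).$$
Now use Lemma 3.1(b), (2.1) and Strichartz. ∎

**Lemma 3.3.** *Suppose $E_L+\sup_t\int_{L/4\le|\xi|\le4L}|\hat u|^2\le\theta\le\eta_0^2$. Put $z=\chi(D/L)u$ and $\mu=\min(|z|,|u-z|)$. Then*
$$\iint_{L/2\le|\xi_L|\le2L}|u|^p+[\mu]+\|\mathcal Lz-F(z)\|_{X'}^2\le B\theta.$$

*Proof.* Apply Lemma 3.2 with $m=1$ on $L/2\le|\xi|\le2L$ and with $\tilde m$ supported in the larger annulus. Then $\|m(D)u\|_p\le B\theta^{1/2}$, and Lemma 3.1(b) bounds the first term.

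Outside the region of that integral, $\chi(\xi_L/L)\in\{0,1\}$. So Lemma 3.1(b) also bounds $[\mu]$. Finally, (3.1) gives
$$|V-|z|^\alpha|\,|z|\lesssim(|u|+\mu)^\alpha\mu.\tag{3.4}$$
With (2.1) and Lemma 3.1(b), this bounds the last term. ∎

## 4. A long-time estimate for arbitrary solutions

In Lemmas 4.1–4.3 we assume that $E_1\le1$ and $\kappa:=\kappa_1\le1$.

Fix a smooth $\psi\ge0$, supported in $|\xi|\le d$, with $\sum_{n\in\mathbb Z^d}\psi(\xi-n)=1$. Put
$$u_n=\psi(D-n)u,\qquad\tilde u_n=\chi((D-n)/d)u,\qquad U_n=(\omega*|u_n|^2)^{1/2}.$$
Up to constants, $U_n$ is constant on unit cubes and dominates $u_n$ and its images under smooth unit-scale multipliers.

**Lemma 4.1.** *There are $\varrho_n\ge|\tilde u_n|^2$ and $h(t)\ge0$, with $\int\varrho_n\,dx\le2M$ and $\int_Ih\le B$, for which the following holds. Let $|\nu|=1$, $y,b\in\mathbb R$ and $\Gamma:=n\cdot\nu-b\ge C_0$. Put $r=y+2bt-x\cdot\nu$. Then*
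$$\frac d{dt}\int\arctan(r)\varrho_n\,dx\le-\frac\Gamma2\int\langle r\rangle^{-2}\varrho_n\,dx+h(t).\tag{4.1}$$
*Consequently*
$$\iint\langle r\rangle^{-2}U_n^2\le B/\Gamma.\tag{4.2}$$

*Proof.* Choose cutoffs $0\le\chi_j\le1$ supported in $|\xi|\le4d$, with $\chi_0=\chi(\cdot/d)$, with $\chi_{j+1}=1$ on $\operatorname{supp}\chi_j$, and with $|\check\chi_j|\le C^{j+1}\omega$. Put $z_j=\chi_j(D-n)u$.

The linear contribution to $\frac d{dt}\int\arctan(r)|z_j|^2$ is
$$2\int\langle r\rangle^{-2}\big(b|z_j|^2-\nu\cdot\operatorname{Im}(\bar z_j\nabla z_j)\big)\le-\Gamma\int\langle r\rangle^{-2}|z_j|^2.$$
Here we used $|(D-n)z_j|^2\lesssim\omega*|z_j|^2$ and took $C_0$ large.

For $T=\chi_j(D-n)\arctan(r)\chi_j(D-n)$ we have $|\operatorname{Im}\sigma_T|\le C^{j+1}\langle r\rangle^{-2}\chi_j(\xi-n)$. By Lemma 3.1(b,c), the nonlinear contribution is therefore at most
$$C^{j+1}\Big(\mathcal E_1+\int\langle r\rangle^{-2}|z_{j+1}|^p\Big).$$

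Set $\varrho_n=\sum_jK^{-j}|z_j|^2$ with $K=K(d)$ large, and use
$$K^{-j}C^{j+1}|z_{j+1}|^p\le K^{-j-1}|z_{j+1}|^2+K^{1-j}C^{2j+2}|z_{j+1}|^{2+2\alpha}.$$
The first term is absorbed by the linear contribution. Since $|z_j|\le B$, (3.2) gives $\int|z_j|^{2+2\alpha}\le BC^j\int\Phi(|u|)$. This proves (4.1) with $h=B(\mathcal E_1+\int\Phi(|u|))$. Integrating in time and using $U_n^2\lesssim\omega*\varrho_n$ gives (4.2). ∎

**Lemma 4.2.** *(a) If $\hat w$ is supported in $|\xi-n|\ge4C_0$, then $\iint U_n^\alpha|w|^2\le B\kappa^c\|w\|_Y^2$.*

*(b) Put $U_{n,n'}=\max(U_n,U_{n'})^\alpha\min(U_n,U_{n'})^2$. If $|n-n'|\ge8C_0$, then $\iint U_{n,n'}\le B\kappa^c$.*

*Proof.* (a) Apply (4.2) with $\nu=(n-\xi)/|n-\xi|$ and $b=\xi\cdot\nu$. This shows that Lemma 2.2 applies to $\rho=U_n^2$, which handles the region $U_n^\alpha\le\lambda^2$. On the complement, (3.2) gives
$$\iint_{U_n^\alpha>\lambda^2}U_n^p\lesssim\lambda^{-3/2}\kappa.\tag{4.3}$$
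Use Hölder there, and take $\lambda=\kappa^{1/3}$.

(b) The conclusions of the preceding lemmas are preserved by rotations and Galilean transformations. So we may take the two centres to be $\pm\Gamma e_1$ with $\Gamma\ge4C_0$. We label them by $\pm$.

*Step 1: a partition into rectangles.* Let
$$a_\pm(t,y)=\int\arctan(y-x_1)\varrho_\pm\,dx\mp\int_{\min I}^th.$$
Both functions are bounded by $B$ and nondecreasing in $y$. By (4.1), $a_+$ is nonincreasing in $t$ and $a_-$ is nondecreasing in $t$.

Fix a small $\eta_1(d)>0$. For integers $|j|\le B$ let
$$y_j^\pm(t)=\inf\{y:a_\pm(t,y)\ge j\eta_1\}\in[-\infty,\infty].$$
The curves $y_j^+$ move to the right and the curves $y_k^-$ move to the left. So each relation $y_j^+\le y_k^-$ changes at most once. Split $I$ into at most $B$ intervals $J$ in whose interiors none of these relations changes.

By monotonicity, the intervals swept during $J$ by a plus curve and by a minus curve have disjoint interiors. Cut the $x_1$ axis at the endpoints of all the swept intervals. We obtain at most $B$ rectangles $\Omega=J\times\{y_1<x_1<y_2\}$, each of which avoids all curves of at least one sign.

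Fix one rectangle and suppose, by symmetry, that it avoids the plus curves. Put $W=\min(U_-^\alpha,\lambda^2)$. We claim that
$$\iint_\Omega WU_+^2\le B\lambda^c.\tag{4.4}$$
This implies (b). Indeed, $\alpha\le2$ gives $U_{+,-}\le WU_+^2$ wherever both $U_\pm^\alpha\le\lambda^2$, and (4.3) handles the rest.

If $y_2-y_1\le1$, then (4.4) follows from (4.2). Otherwise the inequality $a_+(t,y_2)-a_+(t,y_1)\le\eta_1$ gives
$$\int_{y_1<x_1<y_2}|\tilde u_+|^2\,dx\lesssim\eta_1\qquad(t\in J).\tag{4.5}$$

*Step 2: a Strichartz bound on the rectangle.* Let $\vartheta(x_1)$ be a smooth cutoff that equals $1$ on $[y_1,y_2]$ and is supported in $[y_1-1,y_2+1]$. Then
$$\mathcal L(\vartheta u_+)=\vartheta\mathcal Lu_++g_1+g_2,$$
where $g_i$ is supported in the unit layer at $y_i$ and is absent if $y_i$ is infinite. By (4.2), $\|g_i\|_2\le B\Gamma^{1/2}$.

Let $P=\chi((D_1-\Gamma)/d)$, so that $Pu_+=u_+$. By (4.2) again, $\|u_+-P(\vartheta u_+)\|_{L^2(\Omega)}\le B$. By nonstationary phase, the kernel of $Pe^{it\partial_1^2}$ is
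$$O\big(\langle|x_1|+\Gamma|t|\rangle^{-10}\big)\qquad\text{when }x_1\operatorname{sgn}t\le1.\tag{4.6}$$
The evolution in the other variables is unitary.

Write Duhamel's formula for $P(\vartheta u_+)$ from the left endpoint of $J$. Define $w$ by deleting $g_2$ from this formula and integrating the $g_1$ term over all of $J$. On $\Omega$, both changes involve the kernel only in the region (4.6). By Young's inequality they have $L^2(\Omega)$ norm $\lesssim\Gamma^{-1}\|g_i\|_2$. Hence
$$\|u_+-w\|_{L^2(\Omega)}\le B.$$

By $TT^*$ and (4.6), the free wave generated by $g_1$ has $L^2_x$ norm $\lesssim\Gamma^{-1/2}\|g_1\|_2\le B$. Also $\vartheta|u_+|\le1_\Omega|w|+|f|$ with $\|f\|_2\le B$, and Bernstein's inequality gives $\||\tilde u_+|^\alpha\|_{L^\infty L^d}\le B$. So Lemma 3.2, (2.1) and (4.5) give
$$\|w\|_{Y(J)}\le B+C\|\vartheta|\tilde u_+|^\alpha u_+\|_{X'(J)}\le B+C\eta_1^{\alpha/2}\|w\|_{Y(J)}.$$
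Thus $\|w\|_{Y(J)}\le B$. Lemma 2.2 with $\rho=U_-^2$ now gives $\iint_\Omega W|u_+|^2\le B\lambda^c$.

Finally, concavity and $\omega*\omega\lesssim\omega$ give $\omega*W\lesssim W$. Therefore
$$\iint_\Omega WU_+^2\lesssim\iint_\Omega W|u_+|^2+\lambda^2\sum_i\iint\langle x_1-y_i\rangle^{-2}|u_+|^2\le B\lambda^c.\qquad∎$$

**Lemma 4.3.** *For $0<\gamma\le1$ there is a nonempty $Z\subset\mathbb Z^d$ such that $w=u-\sum_{n\in Z}u_n$ satisfies*
$$|Z|+\|w\|_Y\le B\gamma^{-4},\qquad\|w\|_p\le B(\gamma^c+\gamma^{-C}\kappa^{1/p}).$$

*Proof.* For $\theta\le\eta_0$ let $Z_\theta=\{0\}\cup\{n:\|\tilde u_n\|_{L^\infty L^2}>\theta\}$. By (3.3), $I$ splits into $O(\theta^{-2})$ intervals on which each $\|\tilde u_n(t)\|_{L^2}^2$ varies by at most $\theta^2/2$. Hence $|Z_\theta|\lesssim M\theta^{-4}$. For $n\notin Z_\theta$, Lemma 3.2 gives $\|u_n\|_Y\le B$.

Let $m_\theta=\sum_{n\notin Z_\theta}\psi(\cdot-n)$. The function $w_\theta=m_\theta(D)u$ has mass $O(\theta^2)$ in each unit frequency cube.

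First take $\theta=\theta_*=M^{-C}$ with $C$ large, and drop the subscripts. At frequencies where $m\ne1$, only those $n\notin Z$ within distance $2d$ of $Z$ contribute to $m$. Call this set $\partial Z$. Lemma 3.1(b) then gives
$$V|w|\lesssim|w|^{1+\alpha}+V\sum_{n\in\partial Z}|u_n|+V|f|,\qquad[f]\le B.$$
Thus $|\mathcal Lw|\lesssim|w|^{1+\alpha}+|g|$ with $\|g\|_{X'}\le B$.

By (3.2), we can split $I$ into at most $B$ intervals on which $\|g\|_{X'}\le1$ and $\|w1_{|w|>1}\|_p\le1/4$. On each interval, as long as $\|w\|_p\le1$, Strichartz and (2.1) give $\|w\|_Y\lesssim M^{1/2}$. Lemma 2.1 then gives
$$\|w\|_p\le\tfrac14+C\theta_*^cM^{1/2}\le\tfrac12.$$
By continuity and summation, $\|w_{\theta_*}\|_Y\le B$.

Now take $\theta=\gamma\theta_*$ and $Z=Z_\theta$. The $Y$ bound follows by subtracting the pieces $u_n$ with $n\in Z_\theta\setminus Z_{\theta_*}$. Since $0\le m_\theta\le m_{\theta_*}$, Lemma 2.1 applies to $w_{\theta_*}$ with the multiplier $m_\theta/m_{\theta_*}$. It gives $\|\min(1,|w_\theta|)\|_p\le B\gamma^c$. On the set $|w_\theta|>1$, use (3.2). ∎

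**Proposition 4.4.** *For every solution of mass at most $M$, every compact $I$ and every $N>0$,*
$$E_N(I)\le B\big(\kappa_N(I)^c+\kappa_N(I)\big).$$

*Proof.* We first show that for integers $R\ge1$,
$$E_1\le1,\ \kappa_1\le1\quad\Longrightarrow\quad E_R\le CR^{-2}+B\kappa_1^c.\tag{4.7}$$

Take $Z$ and $w$ from Lemma 4.3. Put $P^n=\chi((D-n)/9C_0)$ and $\mathcal W=|w|+(\omega*|w|^2)^{1/2}$. Define
$$\mathcal R=\mathcal W^p+|Z|^C\sum_{n\in Z}\Big(U_n^\alpha|(1-P^n)w|^2+\sum_{n'\in Z,\ |n-n'|\ge8C_0}U_{n,n'}\Big).$$
If $\gamma$ is a sufficiently small power of $\kappa_1$, Lemmas 4.2 and 4.3 give $\iint\mathcal R\le B\kappa_1^c$.

Fix $t$. For a unit cube $q$ with centre $x_q$, let $n=n(q)\in Z$ maximize $U_n(x_q)$, and put $v_q=P^nu$. On $3q$ we have
$$|u|+|v_q|\lesssim|Z|U_n+\mathcal W,\qquad|u-v_q|\lesssim|(1-P^n)w|+\sum_{n'\in Z,\ |n-n'|\ge8C_0}U_{n'}.$$
Since $U_{n'}\lesssim U_n$ there, it follows that $\Lambda(u,v_q)\lesssim\mathcal R$ on $3q$.

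Let $\epsilon_q=\int\omega(x-x_q)|u-\pi_q|\,dx$. Jensen's inequality and Lemma 3.1(a) give
$$\sum_q(|c_q|^\alpha\epsilon_q^2+\epsilon_q^p)\lesssim\mathcal E_1.$$
Call $q$ *good* if $|\xi_q-n(q)|\le18C_0$. Put $\xi_q'=\xi_q$ if $q$ is good, and $\xi_q'=n(q)$ otherwise. From $v_q=P^n\pi_q+P^n(u-\pi_q)$ we get, on $3q$,
$$|(D-\xi_q')v_q|\lesssim\epsilon_q,\qquad|v_q|\lesssim1_{q\text{ good}}|c_q|+\epsilon_q.$$

To a subcube of $q$ with side $1/R$ and centre $x'$, assign the plane wave $v_q(x')e^{i(x-x')\cdot\xi_q'}$. The integral terms of $\mathcal E_R$ coming from $q$ total
$$\lesssim\int_{3q}\mathcal R+R^{-2}(|c_q|^\alpha\epsilon_q^2+\epsilon_q^p).$$
Frequency jumps occur only between subcubes of different cubes $q\sim q'$. For each such pair they total
$$\lesssim R^{-1}\min\Big(\sup_q|v_q|,\sup_{q'}|v_{q'}|\Big)^p\min\big(1,|\xi_q'-\xi_{q'}'|/R\big).$$
There are two cases.

* If $|n(q)-n(q')|<8C_0$, then $|\xi_q'-\xi_{q'}'|\lesssim1$. The total is then $\lesssim R^{-2}(\mathsf e_q+\epsilon_q^p+\epsilon_{q'}^p)$.
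* Otherwise, maximality gives $U_{n(q)}\sim U_{n(q')}$ on $q$. The total is then $\lesssim\int_q\mathcal R$.

So $\mathcal E_R\lesssim R^{-2}\mathcal E_1+\int\mathcal R\,dx$, which proves (4.7).

Next choose $R=R(d)$, and then $\epsilon_0=M^{-C}$, so that
$$(R^{3/2}+1)(CR^{-2}+B\epsilon_0^c)\le1.$$
Let $\mathsf H(N)$ be the statement that every interval $J\subset I$ with $\kappa_N(J)\le\epsilon_0$ has $E_N(J)\le1$. It holds for all small $N$, because $S(J)\le\kappa_N(J)+N^2M|I|$.

An interval with $\kappa_{RN}\le\epsilon_0$ splits into at most $R^{3/2}+1$ intervals with $\kappa_N\le\epsilon_0$. So (4.7) shows that $\mathsf H(N)$ implies $\mathsf H(RN)$. Hence $\mathsf H(N)$ holds for all $N$, and $E_N\le1+\kappa_N/\epsilon_0$.

This proves the proposition when $\kappa_N\ge\epsilon_0^2$. Otherwise take $R=\lfloor\kappa_N^{-1/3}\rfloor$. Then $\kappa_{N/R}\le\kappa_N^{1/2}\le\epsilon_0$, and we apply (4.7) at scale $N/R$. ∎

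## 5. Frequency gaps

Define the distribution of relative frequencies by
$$\mathfrak m_t(A)=\int\!\!\int_{|\xi-\xi'|\in A}|\hat u(t,\xi)|^2|\hat u(t,\xi')|^2\,d\xi\,d\xi'.$$
Its total mass is at most $M^2$.

**Proposition 5.1.** *There are $\epsilon=M^{-C_1}$ and $\delta=M^{-C_2}$, with $C_1,C_2$ depending only on $d$, such that the following holds. If $N\ge1$, $t_*\in I$ and*
$$\kappa_1(I)\le\epsilon,\qquad\kappa_N(I)\le\delta,\qquad\mathfrak m_{t_*}([\delta,N/\delta])\le\delta,$$
*then $\kappa_1(I)\le\epsilon/2$.*

*Proof.* Write $\eta$ for quantities of the form $B\epsilon^c$, and $\delta'$ for quantities of the form $B\delta^c$. Here $B$ and $c$ do not depend on $C_1,C_2$. We take $C_1$ large, and then $C_2$ much larger. It suffices to prove $\kappa_1\le\delta'$.

By Proposition 4.4, $E_L\le\eta$ for $L\ge1$, and $E_L\le\delta'$ for $L\ge N$. Call $\zeta\in\mathbb R^d$ a *centre* if
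$$\int_{\delta\le|\xi-\zeta|\le N/\delta}|\hat u(t_*,\xi)|^2\,d\xi\le\delta^{1/2}.$$
By Chebyshev's inequality, the frequencies that are not centres carry mass at most $\delta^{1/2}$ at time $t_*$.

Put $H=N\delta^{-1/2}$. When studying a given centre, we move it to $0$ by a Galilean transformation. This preserves the hypotheses. For dyadic $L$ we then write
$$v=\chi(D/H)u,\qquad v_L=\chi(D/L)v,\qquad w_L=v-v_L,\qquad a_L=\|w_L\|_Y.$$
Fix a dyadic constant $L_0\ge8C_0$, and put $\beta=p/2\in(1,2)$.

### Step 1. Decay away from a centre

By (3.3) at scales $1$ and $H$, the mass in $1\le|\xi|\le2H$ stays below $\eta$. Similarly, the mass in $H/4\le|\xi|\le4H$ stays below $\delta'$. Lemma 3.3 gives
$$\|\mathcal Lv-F(v)\|_{X'}\le\delta',\qquad\|\mathcal Lv_{L_0}-F(v_{L_0})\|_{X'}\le\eta.\tag{5.1}$$

For $L\ge L_0$, both $v$ and $v_L$ differ from $v_1$ by at most $\eta$ in $L^\infty L^2$. Also $|v_1|\lesssim\sum_{|n|\le d+2}U_n$. So Lemma 4.2(a) and (2.1) give
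$$\|F(v)-F(v_L)\|_{X'}\le\eta\,a_L.\tag{5.2}$$
By Strichartz, $a_{L_0}\le\eta+\eta a_{L_0}$. Hence $a_L\lesssim a_{L_0}\le\eta$ for all $L\ge L_0$.

Let $L\ge8L_0$ and $f=v_{L/8}$. Put $\xi'=\xi_1(t,x)$ if $|\xi_1(t,x)|\le2L_0$, and $\xi'=0$ otherwise. Set $f_h(x)=e^{-ih\cdot\xi'}f(x+h)-f(x)$. Taylor's formula gives
$$F(f(x+h))=e^{ih\cdot\xi'}\big(F(f)+F_z(f)f_h+F_{\bar z}(f)\overline{f_h}\big)(x)+O\big(|f_h|^\beta(|f(x)|+|f(x+h)|)^{\alpha/2}\big).$$
As a function of $h$, the main term has frequencies of size at most $3L/4$. It is therefore annihilated by $1-\chi(D_h/L)$. The remainder vanishes at $h=0$. So (2.1) gives
$$\|(1-\chi(D/L))F(f)\|_{X'}\le B\int L^d|\check\chi(Lh)|\,\|f_h\|_p^\beta\,dh.$$

To estimate $f_h$, write $f=v_{L_0}+\sum_{L_0\le L'<L/8}(w_{L'}-w_{2L'})$. Since $(\xi_1-\xi')\chi(\xi_1/L_0)=0$, Lemma 3.1(b) gives
$$\|(Dv_{L_0})(x+h)-\xi'(t,x)v_{L_0}(x+h)\|_p\le\eta\langle h\rangle^C.$$
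Use this and the fundamental theorem of calculus for $v_{L_0}$, and Bernstein's inequality for the other terms. We get
$$\|f_h\|_p\lesssim|h|\langle h\rangle^C\Big(\eta+\sum_{L_0\le L'<L}L'a_{L'}\Big).$$
Combining this with (5.1), (5.2) and Strichartz yields
$$a_L\le C\|w_L(t_*)\|_{L^2}+\delta'+\eta\,a_{L/8}+B\Big(\frac\eta L+\sum_{L_0\le L'<L}\frac{L'}La_{L'}\Big)^\beta.\tag{5.3}$$

Choose $\delta_1=B\delta^c$ at least twice the sum of the first two terms. Choose $\eta_2=B\epsilon^c\ge\eta$ so that $a_L\le\eta_2L^{-\beta}$ for $L_0\le L<8L_0$. We claim that $a_L\le\delta_1+\eta_2L^{-\beta}$ for all $L\ge L_0$.

Assume this below $L$. Since $\beta>1$, the last term of (5.3) is at most $B(\delta_1^\beta+\eta_2^\beta L^{-\beta})$. The induction closes because $\eta$, $B\delta_1^{\beta-1}$ and $B\eta_2^{\beta-1}$ are small. In particular,
$$a_L\le\delta'+L^{-\beta}.\tag{5.4}$$

### Step 2. From centres to the whole solution

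Say that a function has *type* $(A,\theta)$ if it equals $f+g$ with $\|f\|_\infty\le A$ and $\|g\|_p\le\theta$. Suppose that $v$ has type $(A,\theta)$ for every centre. We claim that for every $0<\gamma\le1$,
$$u\text{ has type }\big(B\gamma^{-4}A,\ B\gamma^c+B\gamma^{-C}(\theta+\delta^c)\big).\tag{5.5}$$

Apply Lemma 4.3 at scale $H/4d\ge N$, and let $n\in Z$. If the frequency ball defining $\tilde u_n$ contains a centre, then $u_n$ is a smooth projection of the corresponding $v$. So it has type $(CA,C\theta)$. Otherwise (3.3) gives $\|\tilde u_n\|_{L^\infty L^2}\le\delta'$, and Lemma 3.2 gives $\|u_n\|_p\le\delta'$. This proves (5.5).

By (5.4) and Bernstein, each $v$ has type $(BL_1^{d/2},\delta'+CL_1^{-1})$ for $L_1\ge L_0$. If $u$ has type $(A,\theta)$ with $A\ge1$, then $\kappa_L\lesssim\theta^p+A^CL^{-3/2}\kappa_1$ for $L\ge1$. Take $L_1$ to be a small power of $L$, and $1/\gamma$ a small power of $L_1$. With Proposition 4.4 we obtain
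$$E_L\le BL^{-c}\qquad(1\le L\le\delta^{-1/4}).\tag{5.6}$$

### Step 3. Energy

Fix a centre and a dyadic $L\sim\delta^{-c_1}$. Here $0<c_1(d)\le1/8$ is so small that the terms $\delta'$ in (5.1) and (5.4) are at most $BL^{-\beta}$. Put
$$z=v_L=\chi(D/L)u,\qquad z_0=v_{L_0},\qquad e=\mathcal Lz-F(z).$$
By (5.1), (5.2) and (5.4), $\|e\|_{X'}\le BL^{-\beta}$.

Let $\mathcal H=\int|\nabla z|^2+\frac2p|z|^p$. The definition of a centre and the Gagliardo–Nirenberg inequality give $\mathcal H(t_*)\le BL^2\delta^{1/2}$. Moreover
$$\mathcal H'=2\operatorname{Im}\int\overline{(-\Delta z+F(z))}\,e\,dx.$$

By (5.4), $\|\Delta(z-z_0)\|_X\le BL^{2-\beta}$. Bernstein's inequality from the admissible norm with time exponent $2+2\alpha$ gives
$$\|F(z-z_0)\|_X\lesssim\Big(\sum_{L_0\le L'\le L}L'^{\,2/(1+\alpha)}a_{L'}\Big)^{1+\alpha}\le BL^{2-\beta}.$$
Bernstein and (3.2) give $\|F(z_0)\|_X\lesssim\|z_0\|_{2+2\alpha}^{1+\alpha}\le B$. These three terms change $\mathcal H$ by at most $BL^{2-2\beta}$.

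It remains to treat $\phi=\Delta z_0=m(D)u$, where $m=-|\xi|^2\chi(\xi/L_0)$ is real. We have
$$\int\bar\phi\,e=\int(V-|z|^\alpha)\,z\bar\phi+\int V(u-z)\bar\phi.\tag{5.7}$$
By Lemma 3.1(b) at scale $1$, $\phi=m(\xi_1)z+f_1$ with $[f_1]\lesssim1$. Let $\mu=\min(|z|,|u-z|)$ and $f_2=\mu+|\Delta_hu|$, where $\Delta_h$ is formed with $\xi_L$. Lemmas 3.1(a) and 3.3, together with (5.4) and (5.6), give
$$[f_2]\le B\langle Lh\rangle^5L^{-c}.$$

For the first term of (5.7), use $|\operatorname{Im}(z\bar\phi)|\le|z||f_1|$ and (3.4).

In the second term, $(u-z)\bar\phi$ has frequencies larger than $L/2$. So we may replace $V$ by $V-\chi(4D/L)V$. This is an integral of $V(x)-V(x+h)$ against a normalized Schwartz kernel at scale $1/L$. We have
$$|(u-z)\phi|\lesssim(|u|+\mu)(\mu+|f_1|),\qquad|V(x)-V(x+h)|(|u|+\mu)\lesssim(|u|+f_2)^\alpha f_2.$$

Thus both terms are controlled by averages in $h$ of
$$\iint(|u|+f_2)^\alpha f_2(f_2+|f_1|)\lesssim[f_2]+[f_2]^{1/2}.$$
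They change $\mathcal H$ by at most $BL^{-c}$.

We conclude that $\sup_t\|\nabla z\|_{L^2}\le\delta'$. By Bernstein, $\|v_{L_2}\|_\infty\le L_2^{d/2-1}\delta'$ for $L_2\le L/2$. Take $L_2$ to be a sufficiently small power of $1/\delta$. Then (5.4) shows that $v$ has type $(\delta',\delta')$. Applying (5.5) with $\gamma$ a small power of $\delta$ gives
$$u\text{ has type }(\delta',\delta').\tag{5.8}$$

### Step 4. Interaction Morawetz estimate

Fix a centre, and now write $z=\chi(D/L_0)u$ and $j=\operatorname{Im}(\bar z\nabla z)$. Let $A=|\cdot|*\varphi$, where $\varphi\ge0$ is a radial Schwartz function of integral one with Fourier support in the unit ball. Then $A$ is convex, $|\nabla A|\le1$ and $\Delta A\sim\langle x\rangle^{-1}$. Since $d\ge3$, also $-\Delta^2A\ge0$.

The functional
$$\int\!\!\int\nabla A(x-y)\cdot j(x)\,|z(y)|^2\,dx\,dy$$
is bounded by $B$. The linear contribution to its time derivative is nonnegative, by the interaction Morawetz identity [CKSTT2, PV], that is, the virial identity for $z(x)z(y)$ with weight $A(x-y)$.

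The nonlinear contribution is given by Lemma 3.1(c) at scale $L_0$, with
$$T=\chi(D/L_0)\big(\tfrac12(b\cdot D+D\cdot b)+b_0\big)\chi(D/L_0),\qquad b=\nabla A*|z|^2,\quad b_0=-\sum_k\partial_kA*j_k.$$
The real functions $b$ and $b_0$ are bounded by $B$ and have Fourier support in the unit ball. So $\operatorname{Im}\sigma_T=-\frac12\operatorname{div}b$ for $|\xi|\le L_0/2$. Also $\sigma_T=0$ for $|\xi|\ge2L_0$, and $|\sigma_T|\le B$ in between.

Lemma 3.3 controls the intermediate region. Hence $\iint_{|\xi_{L_0}|\le2L_0}|u|^p\operatorname{div}b\le B$. By Lemma 3.1(b),
$$\iint|z|^p\big(\langle\cdot\rangle^{-1}*|z|^2\big)\le B.\tag{5.9}$$

Let $\lambda\le1$ be dyadic and put $\ell=\lambda^{-1+1/(4d)}$. Split the set where $|z|^\alpha\sim\lambda^2$ into two parts.

* On the first part, the mean of $|z(x+h)|$ over $|h|\le\ell$ is at least $|z(x)|/2$. There $\langle\cdot\rangle^{-1}*|z|^2\gtrsim\ell^{d-1}\lambda^d\ge\lambda^{5/4}$. By (5.9), this part contributes at most $B\lambda^{-5/4}$ to $\iint|z|^p$.
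* On the second part, $|z(x)|$ is at most twice the mean of $|z(x+h)-e^{ih\cdot\xi_{1/\ell}}z(x)|$. By Lemma 3.1(b) at scale $1/\ell$ and Proposition 4.4, this part contributes $\lesssim E_{1/\ell}\le B\ell^{3/2}$.

The total is at most $B\lambda^{-3/2+3/(8d)}$. Put
$$\Psi(a)=a^p\min(1,a^\alpha)^{3/4-1/(8d)}.$$
Summing in $\lambda$, and using (3.2) where $|z|\ge1$, gives $\iint\Psi(|z|)\le B$.

Apply Lemma 4.3 at scale $1$ with $\gamma=1$. As in Step 2, each $u_n$ with $n\in Z$ either is a smooth projection of such a $z$ or satisfies $\|u_n\|_p\le B$. Since (3.2) also holds for $\Psi$, we get $\iint\Psi(|u|)\le B$.

Finally, by (5.8),
$$\kappa_1\le\iint_{|u|>2\delta'}|u|^p+(2\delta')^{\alpha/(8d)}\iint\Psi(|u|)\le B\delta^c\le\epsilon/2.\qquad∎$$

## 6. Proofs of the theorems

**Proof of Theorem 1.** Let $I_0$ be a compact interval of existence with $S(I_0)>\epsilon$. Put $K=\lceil1/\delta\rceil$. The function $N\mapsto\kappa_N(I)$ is continuous and decreases from $S(I)$ to $0$.

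As long as $S(I_j)>\epsilon$, choose $N_j$ with $\kappa_{N_j}(I_j)=\epsilon$. Split $I_j$ into $K$ intervals with equal $\kappa_{N_j}$, and let $I_{j+1}$ be one with $S(I_{j+1})\ge S(I_j)/K$.

Suppose $N_0,\dots,N_k$ have been defined, and take $t_*\in I_k$. For $j<k$ we have
$$\kappa_{N_{j+1}}(I_{j+1})=\epsilon,\qquad\kappa_{N_j}(I_{j+1})\le\delta\epsilon.$$
Since $\kappa_N\le R^{3/2}\kappa_{RN}$, this forces $N_{j+1}\le N_j/2$. Proposition 5.1, rescaled to $N_{j+1}$, then forces
$$\mathfrak m_{t_*}\big([\delta N_{j+1},N_j/\delta]\big)>\delta.$$

Each positive number lies in $O(\log(1/\delta))$ of these intervals. Hence $k\delta\lesssim M^2\log(1/\delta)$, and the process stops after at most $M^C$ steps. Therefore
$$S(I_0)\le\epsilon K^{M^C}\le\exp(M^{C'}).$$
This bound does not depend on $I_0$, so the solution is global and scatters. ∎

**Proof of Theorem 2.** We may assume that $u_0\ne0$. At the cost of the constant $C_{d,s}$, we may also assume that $M$ is large in terms of $s$.

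Rescale so that $\|u_0\|_{\dot H^s}=\delta^2/(4M)$. The initial mass in $|\xi|\ge\delta/2$ is then at most $\delta^2/(4M^2)$. So $\mathfrak m_0([\delta,\infty))\le\delta$.

For any compact $I\ni0$ we have $\kappa_N(I)\le\delta$ once $N$ is large. Thus Proposition 5.1 shows that $\kappa_1(I)\le\epsilon$ implies $\kappa_1(I)\le\epsilon/2$. By continuity, $\kappa_1(I)\le\epsilon$ for every such $I$.

Now repeat Step 1 of that proposition with $v=u$ and $t_*=0$. By (3.3) and mass conservation, the mass in $|\xi|\ge1$ stays below $\eta$. Since $\mathcal Lu=F(u)$ exactly, (5.3) holds without the term $\delta'$. Using $a_L\le\eta$ in its last term, we get for $L\ge8L_0$
$$a_L\le C\|w_L(0)\|_{L^2}+\frac1M\Big(\frac1L+\sum_{L_0\le L'<L}\frac{L'}La_{L'}\Big),$$
provided $C_1$ was chosen large enough.

Multiply by $L^s$ and take the $\ell^2$ norm over a finite range of dyadic $L$. Because $s<1$ and $M$ is large, Schur's test lets us absorb the sum. Hence $\sum_{L\ge L_0}L^{2s}a_L^2\le C_{d,s}$. Adding the low frequencies gives
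$$\sup_{t\in I}\|u(t)\|_{\dot H^s}\le C_{d,s}M^{1/2}=4C_{d,s}M^{3/2}\delta^{-2}\|u_0\|_{\dot H^s}.$$
This inequality is scale invariant and independent of $I$, and $\delta=M^{-C_2}$. ∎
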